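\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\newcommand{\bbG}{\mathbb G}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\title{Locality and slab percolation for random-cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Schramm's locality conjecture for the random-cluster model with any real cluster-weight $q\ge1$ when the limit graph has polynomial growth. In particular, the critical point of $\bbZ^s\times(\bbZ/n\bbZ)^{d-s}$ tends to that of $\bbZ^d$ for all $q\ge1$ and $d>s\ge2$. The same argument shows that the slab percolation threshold of $\bbZ^d$, $d\ge3$, equals the critical point for every $q\ge1$. This was conjectured by Pisztora and was known for $q=1$ and $q=2$. The proof rests on a count of small cuts and a sampling argument, and uses no spin representation. We also observe that, with no assumption on the limit graph, the locality conjecture is false for every $q>2$.
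\end{abstract}

\section{Motivation}

Schramm's locality conjecture \cite{BNP11} predicts that the critical parameter of Bernoulli percolation on a transitive graph is almost determined by a large ball. It is now a theorem: Contreras, Martineau and Tassion \cite{CMT23} treated graphs of polynomial growth, and Easo and Hutchcroft \cite{EH23} the general case. Duminil-Copin and Tassion \cite{DT17} formulated the conjecture for random-cluster models. They proved one of the two inequalities for every cluster-weight $q\ge1$. Using the infrared bound, they proved the other one for the graphs $\bbZ^s\times(\bbZ/2n\bbZ)^{d-s}$ when $q\ge2$ is an integer and $s\ge3$.

On $\bbZ^d$, locality is closely related to a conjecture of Pisztora \cite{Pis96} (see also \cite[Conj.~5.103]{Gri06}): a supercritical random-cluster model should percolate in a thick slab with free boundary conditions. For $q=1$ this is the Grimmett--Marstrand theorem \cite{GM90}, of which \cite{DER26} gives a new proof. For $q=2$ it is due to Bodineau \cite{Bod05}, with a shorter proof by Severo \cite{Sev24}, and the method was recently extended to a large class of real-valued spin models \cite{GKP26}. These last three works start from the positivity of the surface tension, which they derive from a correlation inequality for spins. To our knowledge, Pisztora's conjecture was open for all other values of $q$; see for instance \cite{HK26}.

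This note proves locality for all $q\ge1$ and all limit graphs of polynomial growth (Theorem~\ref{thm:main}), and Pisztora's conjecture for all $q\ge1$ (Theorem~\ref{thm:slab}). These results answer Questions 4, 5 and 6 of \cite{DT17}. We begin by showing that some assumption on the limit graph is needed (Proposition~\ref{prop:counter}).

\section{The conjecture for random-cluster models}

\paragraph{The model}
Let $\bbG$ be an infinite, connected, locally finite transitive graph of degree $\Delta$, with a fixed vertex $0$. Write $B_n(x)$ for the ball of radius $n$ around $x$, seen as an induced subgraph, and $S_n(x)$ for the sphere. We omit $x$ when $x=0$. For a finite induced subgraph $G=(V,E)$, let $\partial G$ be the set of vertices of $G$ with a neighbour outside $V$. A boundary condition $\xi$ is a partition of $\partial G$. For $p\in(0,1)$ and $q\ge1$, the random-cluster measure gives to a set $\omega\subset E$ of open edges the probability
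\[
\phi^\xi_{G,p}[\omega]\ \propto\ \big(\tfrac p{1-p}\big)^{|\omega|}q^{k_\xi(\omega)},
\]
where $k_\xi(\omega)$ is the number of connected components of $(V,\omega)$ after each class of $\xi$ is identified to a point. The free and wired boundary conditions are denoted by $0$ and $1$, and the corresponding infinite-volume limits by $\phi^0_{\bbG,p}$ and $\phi^1_{\bbG,p}$. We use the same notation for expectations. Clusters and connections ($\lr$) always refer to open paths, and \emph{never use the identifications made by $\xi$}. Set
\[
p_c(\bbG,q):=\inf\{p:\phi^1_{\bbG,p}[0\lr\infty]>0\}.
\]

We use freely the FKG inequality, monotonicity in $p$ and $\xi$, the domain Markov property and finite energy \cite[Ch.~3--4]{Gri06}. When $\bbG$ is amenable, for instance of polynomial growth, the two infinite-volume measures are ergodic, have at most one infinite cluster, and coincide for all but countably many $p$. See \cite[Thms~4.19, 4.33, 4.63]{Gri06}, whose proofs apply to amenable transitive graphs, and \cite{Jon99}. We call $p\in(0,1)$ \emph{regular} if $\phi^0_{\bbG,p}=\phi^1_{\bbG,p}$.

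\paragraph{Local convergence}
We write $\bbG_n\to\bbG$ if each ball of $\bbG$ is isomorphic, as a rooted graph, to the ball of the same radius in $\bbG_n$ for all large $n$. The conjecture of \cite{DT17} is the following. It is stated there for $q>0$, but we only consider $q\ge1$.

\begin{conjecture}\label{conj}
If $\bbG_n\to\bbG$ and $p_c(\bbG_n,q)<1$ for all $n$, then $p_c(\bbG_n,q)\to p_c(\bbG,q)$.
\end{conjecture}

Two general facts are available. The first is the mean-field bound of \cite{DRT19},
\begin{equation}\label{eq:mf}
\phi^1_{\bbG,p}[0\lr\infty]\ge c\,(p-p_c(\bbG,q)),
\end{equation}
where $c>0$ depends only on $p$, $q$ and $\Delta$. The second is its consequence \cite[Prop.~1]{DT17}:
\begin{equation}\label{eq:lsc}
\bbG_n\to\bbG\quad\Longrightarrow\quad\liminf_{n\to\infty}p_c(\bbG_n,q)\ge p_c(\bbG,q).
\end{equation}
The inequality \eqref{eq:lsc} can be strict. The mechanism is the well-known first-order transition on graphs of large girth, and the proposition below is a short deduction from \cite{Hag96} and \cite{BBC23}. It is not used in the rest of the note.

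\begin{proposition}\label{prop:counter}
Conjecture~\ref{conj} is false for every $q>2$.
\end{proposition}

\begin{proof}
Let $\bbG_n$ be the Cayley graph of the free nilpotent group of class $n$ on two generators. Free groups are residually nilpotent, so $\bbG_n$ converges to the $4$-regular tree $\bbT$. The graph $\bbG_n$ is amenable and is transitive on oriented edges. It covers $\bbZ^2$, so $p_c(\bbG_n,1)<1$ by \cite{BS96}, and $p_c(\bbG_n,q)<1$ by comparison with Bernoulli percolation. Put $w=p/(1-p)$, and let $p_*$ correspond to $w_*=\sqrt{q-1}$. We show that
\[
p_c(\bbT,q)<p_*\le\liminf_{n\to\infty}p_c(\bbG_n,q).
\]

Consider the rooted ternary tree of depth $h$ with wired leaves. Let $P_h$ be the probability that the root is connected to the leaves, and $x_h=1+qP_h/(1-P_h)$. The series and parallel laws give, as in \cite{Hag96},
\[
x_0=\infty,\qquad x_{h+1}=g(x_h)^3,\qquad g(x)=\frac{(1+w)x+q-1}{x+w+q-1}.
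\]
Since $g$ is increasing, the wired measure on $\bbT$ percolates as soon as $g(y^3)\ge y$ for some $y>1$. For $w=w_*$ and $t=(q-1)^{1/4}>1$,
\[
g(y^3)-y=\frac{(y-1)(y^2-t^2)(t^2-y)}{y^3+t^2+t^4},
\]
which is positive for $t<y<t^2$. For a fixed such $y$, positivity persists when $w$ is slightly smaller than $w_*$. Hence $p_c(\bbT,q)<p_*$.

Now fix $p<p_*$. By \cite[Thm~1.1 and the formula for $w_c$ following it]{BBC23}, if $H_n$ are finite $4$-regular graphs with girth tending to infinity and $w\le w_*$, then
\[
\frac1{|V(H_n)|}\log\sum_{\omega}w^{|\omega|}q^{k_0(\omega)}\longrightarrow\log q+2\log(1+w/q).
\]
By convexity in $\log w$, the mean density of open edges in $H_n$ tends to $w/(w+q)$. An edge $e=xy$ is open with probability
\[
\tfrac w{w+q}+\big(\tfrac w{w+1}-\tfrac w{w+q}\big)\,\phi_{H_n,p}[x\lr y\text{ off }e].
\]
Thus the average of $\phi_{H_n,p}[x\lr y\text{ off }e]$ over the edges of $H_n$ tends to $0$.

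Let $u_n=\phi^0_{\bbG_n,p}[x\lr y\text{ off }e]$. Choose $R_n\ge n$ such that the same event has probability at least $u_n/2$ under the free measure on $B_{R_n}(x)$. Finitely generated nilpotent groups are residually finite, so we may take for $H_n$ a finite quotient of $\bbG_n$ with the same balls of radius $R_n$. Comparison between boundary conditions then gives $u_n\to0$. By uniqueness of the infinite cluster, finite energy and the FKG inequality,
\[
u_n\ge\phi^0_{\bbG_n,p}[x\lr\infty\text{ off }e]^2\ge\big(\tfrac14\phi^0_{\bbG_n,p}[0\lr\infty]\big)^2 .
\]
So $\phi^0_{\bbG_n,p}[0\lr\infty]\to0$ for all $p<p_*$. Regular parameters are dense, so the same holds for the wired measures. We conclude with \eqref{eq:mf}.
\end{proof}

\section{The case of polynomial growth}

The graph $\bbG$ has \emph{polynomial growth} if $|B_n|$ is bounded by a polynomial in $n$.

\begin{theorem}\label{thm:main}
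Fix a real number $q\ge1$. Let $\bbG_n\to\bbG$, where $\bbG$ has polynomial growth and $p_c(\bbG_n,q)<1$ for all $n$. Then
\[
\lim_{n\to\infty}p_c(\bbG_n,q)=p_c(\bbG,q).
\]
In particular, $p_c(\bbZ^s\times(\bbZ/n\bbZ)^{d-s},q)\to p_c(\bbZ^d,q)$ for all $d>s\ge2$.
\end{theorem}

The last statement removes the three restrictions of \cite[Thm~2]{DT17}: that $q$ be an integer, that $s\ge3$, and that the torus have even width. For $q=1$, the theorem is the main result of \cite{CMT23}. We borrow the geometric part of that paper. Its probabilistic part concerns independent percolation, and we replace it by Theorem~\ref{thm:finite} below.

Theorem~\ref{thm:main} and Proposition~\ref{prop:counter} leave two cases open, which we have not been able to settle.

\begin{question}
Does Conjecture~\ref{conj} hold for all $q\ge1$ when $\bbG$ is amenable? Does it hold for all $\bbG$ when $1<q\le2$?
\end{question}

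\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From now on, $q\ge1$ is fixed, $\bbG$ has polynomial growth, and $p_c:=p_c(\bbG,q)$. We may assume that $p_c<1$, since otherwise \eqref{eq:lsc} suffices. By the theorems of Gromov, Trofimov, Bass and Guivarc'h (see \cite[Sec.~3]{CMT23}), there are then an integer $d\ge2$ and a constant $C_0$ such that
\begin{equation}\label{eq:growth}
C_0^{-1}n^d\le|B_n|\le C_0n^d\qquad\text{for all }n\ge1.
\end{equation}
Theorem~\ref{thm:main} will follow from a finite-size statement.

\begin{theorem}\label{thm:finite}
Let $p>p_c$ and $\eps>0$. For every $r$ large enough, and then for every $L$ large enough, all vertices $x,y$ at distance at most $L$ satisfy
\[
\phi^0_{B_{20L}(x),p}[B_r(x)\lr B_r(y)]\ge1-\eps.
\]
\end{theorem}

What matters here is that the free boundary is at a distance comparable to $L$.

\paragraph{Good vertices}
Given $R>r+1$, call a vertex $x$ \emph{good} if
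\begin{itemize}
\item $B_r(x)\lr S_{R+1}(x)$, and
\item at most one cluster of the restriction of $\omega$ to $B_R(x)$ meets both $B_{r+1}(x)$ and $S_R(x)$.
\end{itemize}
Otherwise, call it \emph{bad}. If $x$ is good, exactly one cluster of $\omega$ meets $B_{r+1}(x)$ and contains a vertex at distance at least $R$ from $x$. We denote it by $\calC(x)$; it meets $B_r(x)$. For good vertices $x$ and $y$, the definition gives:
\begin{itemize}
\item[(a)] if $x$ and $y$ are adjacent, then $\calC(x)=\calC(y)$;
\item[(b)] if they are at distance at least $R+r$ and $B_r(x)\lr B_r(y)$, then $\calC(x)=\calC(y)$.
\end{itemize}

\begin{lemma}\label{lem:good}
Let $p>p_c$ be regular and $\gamma>0$. For every $r$ large enough, there exist $R'>R>r+1$ such that $\phi^\xi_{B_{R'}(x),p}[x\text{ is bad}]\le\gamma$ for all $x$ and $\xi$.
\end{lemma}

\begin{proof}
By ergodicity, $\phi^1_{\bbG,p}[B_r\lr\infty]\ge1-\gamma/3$ for $r$ large. By uniqueness of the infinite cluster, the second condition in the definition fails with probability at most $\gamma/3$ for $R$ large. The measure $\phi^\xi_{B_{R'},p}$ lies stochastically between the free and wired ones, which have the same limit. So the probability of a local event converges as $R'\to\infty$, uniformly in $\xi$.
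\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:lsc}, it suffices to fix a regular $p>p_c$ and to prove that $p_c(\bbG_n,q)\le p$ for $n$ large. Since $p_c(\bbG_n,1)\le p_c(\bbG_n,q)<1$, \cite[Prop.~1.2]{CMT23} provides a constant $A$ with the following property. For all $n\ge A$ and $a\ge1$, there is a set $T$ of vertices of $\bbG_n$, at mutual distance at least $a$, such that Bernoulli site percolation on $T$ has critical parameter at most $3/4$. Here two points of $T$ are neighbours if their distance is at most $4Aa$.

Let $\eps>0$. Take $r,R,R'$ from Lemma~\ref{lem:good} with $\gamma=\eps$, with $r$ also large enough for Theorem~\ref{thm:finite}. Take $L$ large enough for that theorem and such that $a:=L/(4A)\ge2R'$. Let $n\ge A$ be so large that $\bbG_n$ and $\bbG$ have the same balls of radius $41L$. By \eqref{eq:growth}, a ball of radius $40L$ contains at most $D$ points of $T$, where $D$ depends only on $\bbG$ and $A$.

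Declare $x\in T$ \emph{occupied} if it is good and if, for each neighbour $y$ of $x$ in $T$, the balls $B_r(x)$ and $B_r(y)$ are connected inside $B_{20L}(x)$. This event depends only on the edges of $B_{20L}(x)$. Conditionally on all other edges, its $\phi^1_{\bbG_n,p}$-probability is at least $1-(D+1)\eps$. By \cite[Thm~1.3]{LSS97}, the occupied sites dominate a Bernoulli site percolation whose parameter depends only on $D$ and $\eps$, and tends to $1$ as $\eps\to0$. For $\eps$ small, they therefore percolate. By (b), occupied neighbours have the same cluster $\calC(\cdot)$, so $\omega$ has an infinite cluster.
\end{proof}

\paragraph{The main tool}
Let $\pi$ be a probability measure on paths. We say that $\pi$ is \emph{$Q$-spread} if each vertex is visited with probability at most $1/Q$. Given $\pi$ and $r$, set
\[
\mathsf F(\omega):=\pi\big[\text{the endpoints $x,y$ of the path satisfy }B_r(x)\nlr B_r(y)\text{ in }\omega\big].
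\]
The next proposition says that if every ball is likely to be connected to one small set $Z$, then the balls are extremely likely to be connected to each other. It is proved in Section~\ref{sec:prop}.

\begin{proposition}\label{prop:key}
Let $p_c<p<p'<1$ and $\alpha\in(0,1/2)$. There exists $\delta\in(0,1)$ such that, for every $r$ large enough, there exist $c>0$ and $R'>r$ with the following property. Let $G=(V,E)$ be a finite induced subgraph of $\bbG$ with a boundary condition $\xi$, and let $U,Z\subset V$ satisfy
\begin{equation}\label{eq:hyp}
B_{R'}(x)\subset G\quad\text{and}\quad\phi^\xi_{G,p}[B_r(x)\lr Z]\ge1-\delta\qquad\text{for all }x\in U.
\end{equation}
Let $\ell\ge1$, and let $\pi$ be a $Q$-spread measure on paths in $U$ of length at most $\ell$. Then
\[
\phi^\xi_{G,p'}[\mathsf F\ge3\alpha]\le2e^{-k}\qquad\text{whenever}\qquad|Z|/c\le k\le c\,Q\,\ell^{-1/5}.
\]
\end{proposition}

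We apply it twice. First we use wired boundary conditions and paths of length $L^{3/4}$. The resulting bound is strong enough to survive the change to free boundary conditions. This provides a much smaller set $Z$, with which we can treat paths of length $L$.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Assume that $\eps<1$. Fix $p_c<p_1<p_2<p_3<p$ with $p_3$ regular, and put $\alpha_2=\eps/(2^{d+5}C_0^2)$. Let $\delta_2$ be given by Proposition~\ref{prop:key} for $(p_2,p_3,\alpha_2)$. Put $\alpha_1=\delta_2/9$, and let $\delta_1$ be given by the proposition for $(p_1,p_2,\alpha_1)$. Take $r$ large enough for both applications, for Lemma~\ref{lem:good} at $p_3$ with $\gamma=\eps/2$, and for the bound $\phi^1_{\bbG,p_1}[B_r\lr\infty]\ge1-\delta_1$. Below, $L$ tends to infinity and everything else is fixed.

For $1\le\ell\le L$, define $\pi_\ell$ as follows: choose $x$ uniformly in $B_L$, then $y$ uniformly in $B_\ell(x)$, then a uniform geodesic from $x$ to $y$. These paths lie in $U:=B_{2L}$. For any vertex $x$, let $f(x,z)$ be the probability that the path started at $x$ visits $z$. Amenable transitive graphs are unimodular, so the mass-transport principle \cite[Ch.~8]{LP16} gives $\sum_xf(x,z)=\sum_zf(0,z)\le\ell+1$. Thus $\pi_\ell$ is $Q$-spread with $Q=|B_L|/(\ell+1)$. Set
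\[
\mathsf D_p(\ell,M):=\frac1{|B_\ell|}\sum_{y\in B_\ell}\phi^0_{B_M,p}[B_r\nlr B_r(y)].
\]
Let $G$ be a ball containing $B_{3L}$. By transitivity and monotonicity, for $\pi=\pi_\ell$ we have
\begin{equation}\label{eq:avg}
\mathsf D_p(\ell,M)\le\phi^0_{G,p}[\mathsf F]\qquad\text{if $G\subset B_M(x)$ for all $x\in B_L$.}
\end{equation}

\emph{Step 1: large clusters.} Choose $M\in(3L,4L]$ with $|S_M|\le|B_{4L}|/L=O(L^{d-1})$. Take $G=B_M$ with wired boundary conditions, $Z=S_M$ and $\ell=\lfloor L^{3/4}\rfloor$. Then \eqref{eq:hyp} holds at $p_1$ with $\delta_1$, by comparison with $\phi^1_{\bbG,p_1}$. Since $Q\ell^{-1/5}$ is of order $L^{d-9/10}$, we may take $k=L^{d-19/20}$. The density of $\phi^0_{G,p_2}$ with respect to $\phi^1_{G,p_2}$ is at most $q^{|S_M|}$, so
\[
\phi^0_{G,p_2}[\mathsf F\ge3\alpha_1]\le2q^{|S_M|}\exp(-L^{d-19/20})\longrightarrow0.
\]
By \eqref{eq:avg}, $\mathsf D_{p_2}(\ell,5L)\le4\alpha_1$. Let $\calK_x$ be the set of vertices connected to $B_r(x)$. By Markov's inequality, with probability at least $1-8\alpha_1$ the set $\calK_x$ meets $B_r(y)$ for at least half of the $y\in B_\ell(x)$. Hence, for every $x$,
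\begin{equation}\label{eq:vol}
\phi^0_{B_{5L}(x),p_2}\big[|\calK_x|\ge v\big]\ge1-8\alpha_1,\qquad\text{where }v:=\frac{|B_\ell|}{2|B_r|}\text{ is of order }L^{3d/4}.
\end{equation}

\emph{Step 2: most pairs are connected.} Take $G=B_{7L}$ with free boundary conditions. Let $Z$ contain each vertex of $G$ independently with probability $(\log L)^2/v$. The sum
\[
\sum_{x\in U}\phi^0_{G,p_2}\big[|\calK_x|\ge v,\ \calK_x\cap Z=\emptyset\big]
\]
has mean at most $|U|e^{-(\log L)^2}$, which tends to $0$. We can therefore fix a set $Z$ for which this sum is at most $\alpha_1$ and $|Z|=O(L^{d/4}(\log L)^2)$. By \eqref{eq:vol}, the hypothesis \eqref{eq:hyp} holds at $p_2$ with $9\alpha_1=\delta_2$. Now use $\pi_L$, for which $Q\ell^{-1/5}$ is of order $L^{d-6/5}$. Since $d\ge2$, we have $d/4<d-13/10$, and we may take $k=L^{d-13/10}$. Proposition~\ref{prop:key} and \eqref{eq:avg} give
\begin{equation}\label{eq:most}
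\mathsf D_{p_3}(L,8L)\le4\alpha_2\qquad\text{for all large }L.
\end{equation}

\emph{Step 3: all pairs are connected.} Let $x,y$ be at distance at most $L$, and write $\phi=\phi^0_{B_{20L}(x),p_3}$. Take $R$ from Lemma~\ref{lem:good}. At least half of the vertices $z\in B_L(x)$ are at distance at least $R+r$ from both $x$ and $y$. All of them belong to $B_{2L}(x)\cap B_{2L}(y)$. By \eqref{eq:most} with $2L$ in place of $L$, one of them satisfies
\[
\phi[B_r(x)\nlr B_r(z)]+\phi[B_r(y)\nlr B_r(z)]\le\frac{8\alpha_2|B_{2L}|}{|B_L|/2}\le\frac\eps2.
\]
This vertex $z$ is good with probability at least $1-\eps/2$. When it is good and both connections occur, the cluster $\calC(z)$ meets $B_r(x)$ and $B_r(y)$. Monotonicity in $p$ finishes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:prop}

If $\mathsf F$ is large, the clusters can be given two colours so that many paths cross an interface between the colours. An interface at a prescribed place is very unlikely, but there are too many places for a union bound. We show that the colouring can be guessed, up to a few errors, at a cost comparable to that of the event itself. Guessing the colours of $K+1$ points on each path divides the uncertainty on the position of the interface by $K$, while the loss is a factor independent of $K$. We repeat this until the interface is located.

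\paragraph{Two sprinkling inequalities}
For a non-empty decreasing event $D$, let $H_D(\omega)$ be the least number of edges that must be closed in $\omega$ for $D$ to occur. If $D=\{A\nlr A'\}$ for disjoint sets $A,A'$, we write $H_D=\lambda(A,A')$. The first inequality below is the argument of Grimmett and Piza (see \cite[Thm~2.53]{Gri06}), and the second is a version of the inequality of \cite{ACC83}.

\begin{lemma}\label{lem:sprinkle}
For $0<p<p'<1$, there exists $C=C(p,p',q)>0$ such that, for all $G$, $\xi$ and $D$,
\begin{align}
\phi^\xi_{G,p'}[D]&\le\exp\big(-4(p'-p)\,\phi^\xi_{G,p}[H_D]\big),\label{eq:up}\\
\phi^\xi_{G,p}[D]&\ge\exp\big(-C\,\phi^\xi_{G,p'}[H_D]\big).\label{eq:down}
\end{align}
\end{lemma}

\begin{proof}
We drop $G$ and $\xi$. Both $H_D$ and $|\omega|-H_D$ are increasing, and $H_D$ vanishes on $D$. The FKG inequality gives $\phi_u[\,|\omega|\mid D]\le\phi_u[|\omega|]-\phi_u[H_D]$. Hence, for $u\ge p$,
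\[
\frac{\mathrm d}{\mathrm du}\log\phi_u[D]=\frac{\phi_u[\,|\omega|\mid D]-\phi_u[|\omega|]}{u(1-u)}\le-4\phi_p[H_D],
\]
and \eqref{eq:up} follows by integration.

Choose $t\in(0,1)$ with $(1-t)\frac{p'}{p'+(1-p')a}\ge\frac p{p+(1-p)a}$ for $a\in\{1,q\}$. Sample $\omega$ from $\phi_{p'}$, and obtain $\tilde\omega$ by closing each edge independently with probability $t$. If $\tilde\omega=\zeta$ off an edge $e$, then $\omega\supset\zeta$ off $e$. So the conditional probability that $e\in\tilde\omega$ is at least $(1-t)\phi_{p'}[e\in\omega\mid\zeta]\ge\phi_p[e\in\omega\mid\zeta]$. By Holley's criterion \cite[Thm~4.8]{GHM01}, $\tilde\omega$ dominates $\phi_p$. Therefore $\phi_p[D]\ge\mathbb P[\tilde\omega\in D]\ge\phi_{p'}[t^{H_D}]$, and Jensen's inequality gives \eqref{eq:down}.
\end{proof}

\paragraph{Choice of the constants}
The event $\{\mathsf F\ge3\alpha\}$ is decreasing, so we may lower $p'$ and assume that it is regular. Put $\rho=(p'-p)/2$, and choose in this order:
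\begin{itemize}
\item an integer $K$ with $K^{1/5}\ge10/\alpha$, and $\beta=\alpha/(4(K+1))$;
\item $\eta\in(0,1/4)$ with $(e/\eta)^{3\eta}\le e^{\beta/9}$;
\item $\gamma=\min\{e^{-3/\eta},\alpha/(4e)\}$ and $N=\max\{2\Delta,8/(\rho\eta)\}$;
\item $\delta=e^{-CN}$, where $C=C(p,p+\rho,q)$ comes from Lemma~\ref{lem:sprinkle}.
\end{itemize}
None of these depends on $r$. Let $r$ be large enough for Lemma~\ref{lem:good} with $p'$ and $\gamma$, and take $R,R'$ from that lemma. Finally, set
\[
b=|B_{2R'}|,\qquad c_1=\beta\eta/(18b),\qquad c=c_1K^{-1/5}.
\]

Let $G,\xi,U,Z$ be as in the proposition. Note that $Z\ne\emptyset$ by \eqref{eq:hyp}. Write $\phi=\phi^\xi_{G,p'}$ and $\bar\phi=\phi^\xi_{G,p+\rho}$. By \eqref{eq:hyp} and \eqref{eq:down},
\begin{equation}\label{eq:N}
\bar\phi[\lambda(B_r(x),Z)]\ge N\qquad\text{for all $x\in U$ with }B_r(x)\cap Z=\emptyset.
\end{equation}
Call vertices \emph{separated} if their mutual distances exceed $2R'$. By Lemma~\ref{lem:good} and the domain Markov property,
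\begin{equation}\label{eq:sep}
\phi[x_1,\dots,x_j\text{ are all bad}]\le\gamma^j\qquad\text{for separated }x_1,\dots,x_j\in U.
\end{equation}
A probability measure $\mu$ on $U$ is \emph{$Q$-spread} if its atoms are at most $1/Q$.

\begin{lemma}\label{lem:bad}
If $\mu$ is $Q$-spread and $1\le k\le c_1Q$, then $\phi[\mu(\text{bad vertices})\ge\alpha/2]<e^{-k}$.
\end{lemma}

\begin{proof}
Let $m=\lceil2k\rceil$, so that $mb/Q\le3c_1b\le\alpha/4$. Sample $X_1,\dots,X_m$ from $\mu$, independently of each other and of $\omega$. On the event considered, each $X_i$ is bad and separated from the previous ones with conditional probability at least $\alpha/2-mb/Q\ge\alpha/4$. By \eqref{eq:sep}, the $X_i$ are separated and all bad with probability at most $\gamma^m$. So the event has probability at most $(4\gamma/\alpha)^m\le e^{-m}$.
\end{proof}

\paragraph{Counting cheap colourings}
For a separated set $W\subset U$ and $\tau\in\{+,-\}^W$, let $A^\pm(\tau)$ be the union of the balls $B_r(x)$ with $\tau_x=\pm$. Define the deterministic quantity
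\[
\kappa(\tau):=\bar\phi\big[\lambda(A^+(\tau),A^-(\tau))\big].
\]
By \eqref{eq:up},
\begin{equation}\label{eq:cost}
\phi[A^+(\tau)\nlr A^-(\tau)]\le e^{-4\rho\kappa(\tau)}.
\end{equation}
We now show that few $\tau$ have a small value of $\kappa$. The idea of bounding the Vapnik--Chervonenkis dimension of small cuts by packing disjoint paths comes from work on network failures \cite{Kle03,KSS08}. We use two classical results.
\begin{itemize}
\item (Sauer--Shelah \cite{Sau72}.) A family $\calF\subset\{+,-\}^W$ \emph{shatters} $S\subset W$ if every element of $\{+,-\}^S$ is the restriction of a member of $\calF$. If $|W|\le m$ and $\calF$ shatters no set of size greater than $\eta m$, then $|\calF|\le\sum_{i\le\eta m}\binom mi\le(e/\eta)^{\eta m}$.
\item (Lov\'asz--Cherkassky \cite{Lov76,Che77}.) Consider a finite multigraph with even degrees and a set of at least two terminals. For a terminal $t$, let $\lambda_t$ be the least size of an edge cut separating $t$ from the other terminals. Then there are $\frac12\sum_t\lambda_t$ edge-disjoint paths, each joining two distinct terminals and having no terminal as an inner vertex.
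\end{itemize}

\begin{lemma}\label{lem:count}
Let $W\subset U$ be separated, with $|W|\le m$ and $|Z|\le\eta m/4$. Then at most $(e/\eta)^{\eta m}$ elements $\tau\in\{+,-\}^W$ satisfy $\kappa(\tau)\le m/\rho$.
\end{lemma}

\begin{proof}
Let $S$ be shattered by these elements. We must show that $|S|\le\eta m$. Let $S'$ be the set of $x\in S$ with $B_r(x)\cap Z=\emptyset$. The balls are disjoint, so $|S|\le|S'|+|Z|$, and we may assume that $S'\ne\emptyset$. Since $\kappa$ can only decrease under restriction, $\kappa(\tau)\le m/\rho$ for every $\tau\in\{+,-\}^{S'}$.

Fix $\omega$. In the graph $(V,\omega)$, contract $Z$ and each ball $B_r(x)$, $x\in S'$, to a terminal, and double every edge. The terminal of $x$ has $\lambda_x\ge2\lambda(B_r(x),Z)$. The Lov\'asz--Cherkassky theorem thus gives at least $\sum_{x\in S'}\lambda(B_r(x),Z)$ paths, of which at most $2\Delta|Z|$ end at $Z$. The others are open paths of $\omega$ between distinct balls, and each edge is used by at most two of them.

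Choose $\tau\in\{+,-\}^{S'}$ uniformly. Each of these paths joins $A^+(\tau)$ to $A^-(\tau)$ with probability $1/2$, and closing an edge destroys at most two of them. So the mean of $\lambda(A^+(\tau),A^-(\tau))$ over $\tau$ is at least
\[
\tfrac14\Big(\sum_{x\in S'}\lambda(B_r(x),Z)-2\Delta|Z|\Big).
\]
Averaging over $\omega$ under $\bar\phi$ and using \eqref{eq:N}, we get $N|S'|\le4m/\rho+2\Delta|Z|$. By the choice of $N$, this gives $|S'|\le\eta m/2+|Z|$. Hence $|S|\le\eta m/2+2|Z|\le\eta m$.
\end{proof}

\paragraph{Guessing the colouring}
A \emph{colouring} is a map $\sigma:U\to\{+,-\}$. It is \emph{admissible} for $\omega$ if $\sigma_x=\sigma_y$ whenever $x$ and $y$ are good and $\calC(x)=\calC(y)$. The next proof compares two colourings on a random sample, as is usual in Vapnik--Chervonenkis theory.

\begin{lemma}\label{lem:guess}
Let $\mu$ be $Q$-spread and $|Z|/c_1\le k\le c_1Q$. Let $\mathcal E$ be an event with $\phi[\mathcal E]\ge e^{-k}$, and for each $\omega\in\mathcal E$ let $\sigma^\omega$ be an admissible colouring. Then there is a deterministic colouring $\sigma^*$ such that
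\[
\phi\big[\omega\in\mathcal E,\ \mu(\sigma^\omega\ne\sigma^*)\le\beta\big]\ge e^{-5k}.
\]
\end{lemma}

\begin{proof}
Let $m=\lceil8k/\beta\rceil$. Since $k\ge1$, we have $m\le9k/\beta$. Therefore $mb/Q\le\eta/2$, and also $|Z|\le\eta m/4$. Let $X=(X_1,\dots,X_m)$ be an independent sample from $\mu$. Call an index $i$ \emph{isolated} if $X_i$ is at distance greater than $2R'$ from all $X_j$ with $j\ne i$. Each index fails to be isolated with probability at most $mb/Q$. So, with probability at least $1/2$, all but at most $\eta m$ indices are isolated. Fix such an $X$, and identify isolated indices with the corresponding vertices.

Let $\calF$ be the set of $\tau\in\{+,-\}^m$ for which some set $W$ of isolated indices satisfies $|W|\ge(1-2\eta)m$ and $\kappa(\tau|_W)\le m/\rho$. We count the choices of $W$, of $\tau$ off $W$, and of $\tau$ on $W$. Lemma~\ref{lem:count} gives
\[
|\calF|\le\Big(\frac e{2\eta}\Big)^{2\eta m}\,2^{2\eta m}\,\Big(\frac e\eta\Big)^{\eta m}\le e^{\beta m/9}\le e^k.
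\]

Suppose that $\omega\in\mathcal E$ and that $\sigma^\omega(X):=(\sigma^\omega_{X_i})_{i\le m}$ is not in $\calF$. Let $W$ be the set of isolated indices that are good, and let $\tau=\sigma^\omega|_W$. By admissibility and (b), $A^+(\tau)\nlr A^-(\tau)$. Moreover, either more than $\eta m$ isolated indices are bad, or $|W|\ge(1-2\eta)m$ and then $\kappa(\tau)>m/\rho$. There are at most $3^m$ pairs $(W,\tau)$. Hence, by \eqref{eq:sep} and \eqref{eq:cost},
\[
\phi[\omega\in\mathcal E,\ \sigma^\omega(X)\notin\calF]\le2^m\gamma^{\eta m}+3^me^{-4m}\le(2e^{-3}+3e^{-4})^m\le\tfrac12e^{-m}\le\tfrac12\phi[\mathcal E].
\]

Let $\omega$ and $\omega'$ be independent with law $\phi[\,\cdot\mid\mathcal E]$. By the last display and the Cauchy--Schwarz inequality, $\sigma^\omega(X)=\sigma^{\omega'}(X)$ with probability at least $1/(4|\calF|)$. Averaging now over $X$ as well, this equality has probability at least $e^{-k}/8$. On the other hand, two fixed colourings with $\mu(\sigma\ne\sigma')>\beta$ agree on $X$ with probability at most $e^{-\beta m}\le e^{-8k}$. Therefore
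\[
\mathbb P\big[\mu(\sigma^\omega\ne\sigma^{\omega'})\le\beta\big]\ge\tfrac18e^{-k}-e^{-8k}\ge e^{-4k}.
\]
Fix an $\omega'$ for which the conditional probability is at least $e^{-4k}$, and take $\sigma^*=\sigma^{\omega'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $J\ge0$ be the least integer with $K^J\ge\ell$. We allow consecutive vertices of a path to be equal, and repeat the last vertex so that all paths have length $K^J$. Put $k_j=5^jk$ and $Q_j=(\alpha/2)^jQ$. Since $(10/\alpha)^J\le(K\ell)^{1/5}$, the assumption on $k$ gives
\begin{equation}\label{eq:range}
|Z|/c_1\le k_j\le c_1Q_j\qquad\text{for }0\le j\le J.
\end{equation}
A colouring \emph{splits} a path if it gives different colours to its two endpoints. For a measure $\pi'$ on paths, let $\mathcal E(\pi')$ be the event that some admissible colouring splits a set of paths of $\pi'$-measure at least $\alpha$.

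Apply Lemma~\ref{lem:bad} to the law of a uniformly chosen endpoint under $\pi$. Outside an event of probability at most $e^{-k}$, the paths with a bad endpoint have measure less than $\alpha$. If in addition $\mathsf F\ge3\alpha$, then the paths whose endpoints $x,y$ are good and satisfy $\calC(x)\ne\calC(y)$ have measure at least $2\alpha$. Toss a fair coin for each cluster, give each good $x$ the colour of $\calC(x)$, and colour the bad vertices arbitrarily. This splits half of these paths on average, so $\mathcal E(\pi)$ occurs. It thus suffices to prove that $\phi[\mathcal E(\pi)]<e^{-k}$.

Assume the contrary. Starting from $\pi_0=\pi$, we construct for each $j\le J$ a $Q_j$-spread measure $\pi_j$ on paths of length $K^{J-j}$ such that
\begin{equation}\label{eq:ind}
\phi[\mathcal E(\pi_j)]\ge e^{-k_j}.
\end{equation}
Suppose that $\pi_j$ is constructed and $j<J$. Divide each path into $K$ consecutive pieces of equal length. Let $\mu$ be the law of a uniform choice among the $K+1$ division points, endpoints included. It is $Q_j$-spread. For $\omega\in\mathcal E(\pi_j)$, let $\sigma^\omega$ be a colouring that witnesses this event. By \eqref{eq:range} and Lemma~\ref{lem:guess}, there are a colouring $\sigma^*$ and an event $\mathcal E'\subset\mathcal E(\pi_j)$, with $\phi[\mathcal E']\ge e^{-k_{j+1}}$, on which
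\begin{equation}\label{eq:err}
\pi_j\big[\sigma^\omega\ne\sigma^*\text{ at some division point}\big]\le(K+1)\beta=\alpha/4.
\end{equation}
Let $\Gamma$ be the deterministic set of paths split by $\sigma^*$. Since $\mathcal E'$ is not empty, \eqref{eq:err} implies $\pi_j[\Gamma]\ge\alpha/2$. In each path of $\Gamma$, select a piece that is split by $\sigma^*$. Let $\pi_{j+1}$ be the law of the selected piece under $\pi_j[\,\cdot\mid\Gamma]$. It is $Q_{j+1}$-spread. By \eqref{eq:err}, on $\mathcal E'$ the pieces not split by $\sigma^\omega$ have $\pi_{j+1}$-measure at most $1/2$. Since $\alpha<1/2$, we get $\mathcal E'\subset\mathcal E(\pi_{j+1})$, which proves \eqref{eq:ind} for $j+1$.

The paths of $\pi_J$ have length one. By (a), such a path can be split by an admissible colouring only if it has a bad endpoint. So on $\mathcal E(\pi_J)$, the law of a uniformly chosen endpoint gives mass at least $\alpha/2$ to the bad vertices. This law is $Q_J$-spread, so Lemma~\ref{lem:bad} and \eqref{eq:range} give $\phi[\mathcal E(\pi_J)]<e^{-k_J}$. This contradicts \eqref{eq:ind}.
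\end{proof}

\section{The slab percolation threshold}

We now take $\bbG=\bbZ^d$ with $d\ge3$, and write $\Lambda^s_{M,n}$ for the box $[-M,M]^s\times[-n,n]^{d-s}$ in $\bbZ^d$. Pisztora's slab percolation threshold is
\[
\hat p_c(\bbZ^d,q):=\inf\Big\{p:\ \text{for some $n$,}\ \inf_{M\ge n}\ \inf_{x,y\in\Lambda^{d-1}_{M,n}}\phi^0_{\Lambda^{d-1}_{M,n},p}[x\lr y]>0\Big\}.
\]

\begin{theorem}\label{thm:slab}
Let $d\ge3$, $q\ge1$ and $p>p_c(\bbZ^d,q)$. There exist $n$ and $c>0$ such that, for all $2\le s\le d-1$, all $M\ge n$ and all $x,y\in\Lambda^s_{M,n}$,
\[
\phi^0_{\Lambda^s_{M,n},p}[x\lr y]\ge c.
\]
In particular, $\hat p_c(\bbZ^d,q)=p_c(\bbZ^d,q)$.
\end{theorem}

\begin{proof}
By monotonicity, we may assume that $p$ is regular. We start with $s=2$. Given $\eps>0$, choose $r,R,R'$ and $L\ge2R'$ as in the proof of Theorem~\ref{thm:main}. Put $n=20L$ and $\Lambda=\Lambda^2_{M,n}$. The set
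\[
T=\{x\in(L\bbZ)^2\times\{0\}^{d-2}:B_{20L}(x)\subset\Lambda\}
\]
is a non-empty square grid, in which points at distance $L$ are neighbours. Define occupied sites as in the proof of Theorem~\ref{thm:main}. The argument given there applies with $D=81^2$. Under $\phi^0_{\Lambda,p}$, the occupied sites therefore dominate a Bernoulli site percolation whose parameter tends to $1$ as $\eps\to0$. By the Peierls argument, we can fix $\eps$, independently of $M$, so that any two sites of $T$ are joined by a path of occupied sites with probability at least $1/2$. By (b),
\[
\phi^0_{\Lambda,p}[B_r(x)\lr B_r(y)]\ge1/2\qquad\text{for all }x,y\in T.
\]
Every vertex of $\Lambda$ is within distance $21dL$ of $T$. By the FKG inequality and finite energy, we may require in addition that all edges of $\Lambda$ within distance $22dL$ of $x$ or $y$ be open, at a cost that does not depend on $M$. This proves the case $s=2$, with some constant $c_2>0$.

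For general $s$, two vertices of $\Lambda^s_{M,n}$ that differ in a single coordinate belong to a common copy of $\Lambda^2_{M,n}$ inside $\Lambda^s_{M,n}$. Changing one coordinate at a time and using the FKG inequality, we obtain the claim with $c=c_2^d$. This gives $\hat p_c\le p_c$. The reverse inequality holds because the free measure on a box is dominated by $\phi^1_{\bbZ^d,p}$.
\end{proof}

\begin{corollary}
Let $d\ge3$ and $q\ge1$.
\begin{enumerate}
\item For $2\le s\le d-1$, the critical point of $\bbZ^s\times\{0,\dots,n\}^{d-s}$ tends to $p_c(\bbZ^d,q)$ as $n\to\infty$.
\item For every integer $q\ge2$, the slab threshold of the $q$-state Potts model on $\bbZ^d$ equals its critical inverse temperature.
\item For every $p>p_c(\bbZ^d,q)$, there exists $c>0$ such that $\phi^1_{\bbZ^d,p}[0\lr x,\ 0\nlr\infty]\le e^{-c\|x\|}$ for all $x$.
\end{enumerate}
\end{corollary}

\begin{proof}
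The measure on a slab is dominated by $\phi^1_{\bbZ^d,p}$ and dominates the free measure on each of its boxes, so the first item follows from Theorem~\ref{thm:slab}. The second is the identity $\hat p_c=p_c$ read through the Edwards--Sokal coupling. The third holds for $p>\hat p_c$ by \cite[Thm~5.104]{Gri06}.
\end{proof}

The surface-order large deviations of \cite{Pis96} and the Wulff construction for Potts models of \cite{CP01} were proved above the slab threshold, at parameters where the free and wired measures agree. They now hold in the whole supercritical phase, outside an at most countable set of parameters. This set is empty for $q=2$ \cite{Bod06}. Our argument avoids it and gives no information about it.

\begin{question}
For $d\ge3$ and $q\ge1$, is every $p\in(p_c(\bbZ^d,q),1)$ regular?
\end{question}

\begin{thebibliography}{GKP+26}

\bibitem[ACC+83]{ACC83} M.~Aizenman, J.~T.~Chayes, L.~Chayes, J.~Fr\"ohlich and L.~Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. {\em Comm. Math. Phys.}, 92:19--69, 1983.

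\bibitem[BBC23]{BBC23} F.~Bencs, M.~Borb\'enyi and P.~Csikv\'ari. Random cluster model on regular graphs. {\em Comm. Math. Phys.}, 399, 2023. arXiv:2205.06565.

\bibitem[BNP11]{BNP11} I.~Benjamini, A.~Nachmias and Y.~Peres. Is the critical percolation probability local? {\em Probab. Theory Related Fields}, 149:261--269, 2011.

\bibitem[BS96]{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\bbZ^d$, many questions and a few answers. {\em Electron. Commun. Probab.}, 1:71--82, 1996.

\bibitem[Bod05]{Bod05} T.~Bodineau. Slab percolation for the Ising model. {\em Probab. Theory Related Fields}, 132:83--118, 2005.

\bibitem[Bod06]{Bod06} T.~Bodineau. Translation invariant Gibbs states for the Ising model. {\em Probab. Theory Related Fields}, 135:153--168, 2006.

\bibitem[CP01]{CP01} R.~Cerf and \'A.~Pisztora. Phase coexistence in Ising, Potts and percolation models. {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 37:643--724, 2001.

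\bibitem[Che77]{Che77} B.~V.~Cherkassky. A solution of a problem on multicommodity flows in a network. {\em Ekonom. i Mat. Metody}, 13:143--151, 1977.

\bibitem[CMT23]{CMT23} D.~Contreras, S.~Martineau and V.~Tassion. Locality of percolation for graphs with polynomial growth. {\em Electron. Commun. Probab.}, 28, 2023. arXiv:2205.10253.

\bibitem[DER+26]{DER26} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

\bibitem[DRT19]{DRT19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for the random-cluster and Potts models via decision trees. {\em Ann. of Math.}, 189:75--99, 2019.

\bibitem[DT17]{DT17} H.~Duminil-Copin and V.~Tassion. A note on Schramm's locality conjecture for random-cluster models. arXiv:1707.07626, 2017.

\bibitem[EH23]{EH23} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983, 2023.

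\bibitem[GHM01]{GHM01} H.-O.~Georgii, O.~H\"aggstr\"om and C.~Maes. The random geometry of equilibrium phases. In {\em Phase Transitions and Critical Phenomena}, vol.~18, pp.~1--142. Academic Press, 2001.

\bibitem[Gri06]{Gri06} G.~Grimmett. {\em The Random-Cluster Model}. Springer, 2006.

\bibitem[GM90]{GM90} G.~R.~Grimmett and J.~M.~Marstrand. The supercritical phase of percolation is well behaved. {\em Proc. Roy. Soc. London Ser. A}, 430:439--457, 1990.

\bibitem[GKP+26]{GKP26} T.~S.~Gunaratnam, D.~Krachun, C.~Panagiotis, R.~Panis and F.~Severo. Supercritical sharpness for the random cluster representation of real-valued spin models. arXiv:2608.18045, 2026.

\bibitem[H\"ag96]{Hag96} O.~H\"aggstr\"om. The random-cluster model on a homogeneous tree. {\em Probab. Theory Related Fields}, 104:231--253, 1996.

\bibitem[HK26]{HK26} U.~T.~Hansen and F.~R.~Klausen. The supercritical loop O(1) and random current models: uniqueness and mixing. arXiv:2603.28520, 2026.

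\bibitem[Jon99]{Jon99} J.~Jonasson. The random cluster model on a general graph and a phase transition characterization of nonamenability. {\em Stochastic Process. Appl.}, 79:335--354, 1999.

\bibitem[Kle03]{Kle03} J.~Kleinberg. Detecting a network failure. {\em Internet Math.}, 1:37--55, 2003.

\bibitem[KSS08]{KSS08} J.~Kleinberg, M.~Sandler and A.~Slivkins. Network failure detection and graph connectivity. {\em SIAM J. Comput.}, 38:1330--1346, 2008.

\bibitem[LSS97]{LSS97} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. {\em Ann. Probab.}, 25:71--95, 1997.

\bibitem[Lov76]{Lov76} L.~Lov\'asz. On some connectivity properties of Eulerian graphs. {\em Acta Math. Acad. Sci. Hungar.}, 28:129--138, 1976.

\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. {\em Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[Pis96]{Pis96} \'A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. {\em Probab. Theory Related Fields}, 104:427--466, 1996.

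\bibitem[Sau72]{Sau72} N.~Sauer. On the density of families of sets. {\em J. Combin. Theory Ser. A}, 13:145--147, 1972.

\bibitem[Sev24]{Sev24} F.~Severo. Slab percolation for the Ising model revisited. {\em Electron. Commun. Probab.}, 29, no.~22, 2024.

\end{thebibliography}

\end{document}
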